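\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}
\usepackage{palatino}
\usepackage{parskip}
\usepackage{enumitem}
\setlist{leftmargin=*}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tO}{\tilde{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Exact Distances and Shortest Paths from a Succinct Encoding of
a Directed Graph of Bounded Hadwiger Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Lu [2023] encodes an $n$-vertex unweighted directed graph $G$ of
bounded Hadwiger number in a string that is succinct for all slim
classes containing $G$ at once. The string yields a shortest path
between two vertices, provided that their distance is at most a
constant fixed in advance. We remove this restriction. Appending
$o(n)$ bits, computable in deterministic polynomial time, supports the
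exact distance between any two vertices in
$2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$ time, and a shortest path in
the same time per edge. The appended bits work with any vertex
labeling and any representation that lists neighbors. Thus,
subpolynomial-time distance queries cost asymptotically no space
beyond the graph itself.

Even for planar graphs, the published exact oracles with subpolynomial
query time take $\omega(n)$ words. For graphs excluding a fixed minor,
they take polynomially more than linear space. Our main tool is a
structural property of directed distances: on a small connected piece
of the boundary of a region, the distance function of a target is the
minimum of $O(1)$ shifted templates, and the number of templates needed
per piece is far smaller than the number of targets.
\end{abstract}

\section{Introduction}
\label{section:1}

\paragraph{Distances in succinct graphs}
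The aim of a succinct graph encoding~\cite{Jacobson89} is to answer
queries on a graph using no more space than is needed to describe it.
For graphs excluding a fixed minor, this has been achieved for local
queries such as degree, adjacency, and neighbor
listing~\cite{BF10,Lu23}. Building on Kowalik and
Kurowski~\cite{KK06}, Lu~\cite{Lu23} added shortest paths of bounded
length, which are still local. The basic global query is the distance
between two arbitrary vertices. Exact distance oracles have a large
literature of their own, but the fast ones are much larger than the
$\Theta(n)$ bits that describe the graph. We show that this gap is not
inherent.

\paragraph{Concepts for graphs and graph classes}
Graphs and paths are directed unless stated otherwise. Minors,
connectivity, degrees, and tree decompositions refer to the underlying
simple undirected graph. The \emph{Hadwiger number} $\eta(G)$ is the
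order of a largest clique minor of $G$. Let $d_G(u,v)$ be the length
of a shortest $uv$-path of $G$, or $\infty$ if $u$ does not reach $v$.
Logarithms are base $2$, and $\tO$ hides factors polynomial in
$\log n$.

Let $\cC_n$ be the set of graphs with at most $n$ vertices in a class
$\cC$. An encoded string is \emph{$\cC$-succinct} if it has at most
$f(n)+o(f(n))$ bits whenever $f$ is a continuous super-additive
function with $\log|\cC_n|\le f(n)+o(f(n))$. Lu's family $\cF$ of
\emph{slim} classes~\cite{Lu23} contains every subgraph-closed class
$\cC$ of bounded Hadwiger number with $\log|\cC_n|=\Omega(n)$. It also
contains classes like trees and plane triangulations, and all of its
members satisfy $\log|\cC_n|=\Theta(n)$. A string is
\emph{$\cF$-succinct} if it is $\cC$-succinct for each slim class
$\cC$ containing the encoded graph. Lu proved that each unweighted
directed graph $G$ with $\eta(G)=O(1)$ has an $\cF$-succinct encoded
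string that labels the vertices by $[n]=\{1,\ldots,n\}$ and lists the
edges at a vertex, with their directions, in $O(1)$ time per edge.

\paragraph{Our result}
\begin{theorem}
\label{theorem:main}
For each $h$ there is a $\delta>0$ with the following property. Let $G$
be a simple unweighted directed graph on $[n]$ with $\eta(G)\le h$. It
takes deterministic polynomial time to compute an
$O(n/\log^\delta n)$-bit string $X_{\textit{dist}}$ such that, for any
vertices $u$ and $v$, the distance $d_G(u,v)$ can be obtained in
\[
2^{O(\sqrt{\log n\log\log n})}
\]
time from $X_{\textit{dist}}$ and $\tO(1)$ entries of the adjacency
lists of $G$. A shortest $uv$-path can be obtained within the same
bounds per edge.
\end{theorem}

Appending $X_{\textit{dist}}$ to Lu's string keeps it $\cF$-succinct
and keeps its constant-time queries. Hence, \emph{every directed graph
of bounded Hadwiger number has an $\cF$-succinct encoding that supports
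unrestricted distance and shortest-path queries in $n^{o(1)}$ time per
output}. Unlike Lu's string, $X_{\textit{dist}}$ is not claimed to be
computable in linear time.

\begin{figure}[t]
\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|}
\hline
graphs & space & query time & references\\
\hline
planar, weighted & $O(n)$ words & $O(n^{1/2+\epsilon})$ & \cite{MS12}\\
planar, weighted & $n\log^{2+o(1)}n$ words & $n^{o(1)}$ & \cite{CGLMPWW23}\\
planar, weighted & $n^{1+o(1)}$ words & $\log^{2+o(1)}n$ & \cite{CGLMPWW23,MP26}\\
planar, undirected, $k$ terminals & $\tO(\sqrt{kn})$ bits & $\tO(n^{3/4})$ & \cite{AGMW18}\\
\hline
$\eta(G)\le h$ & $n^{2-\Omega_h(1)}$ words & $\tO(1)$ & \cite{LW24,KZ25}\\
$\eta(G)\le h$, undirected & succinct & $O(n)$ & \cite{Meintrup26}\\
$\eta(G)\le h$, distance $O(1)$ only & $\cF$-succinct & $O(1)$ & \cite{Lu23}\\
\hline
$\eta(G)\le h$ & $\cF$-succinct & $n^{o(1)}$ & this paper\\
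\hline
\end{tabular}
\end{center}
\caption{Exact distance queries. Graphs are directed and unweighted
unless indicated. The oracle of~\cite{KZ25} also allows weights.}
\label{figure:1}
\end{figure}

\paragraph{Comparing with previous work}
Figure~\ref{figure:1} lists the closest results that we know of. Fast
planar oracles rest on Voronoi diagrams, which were brought to the area
by Cabello~\cite{Cabello19} and Cohen-Addad, Dahlgaard, and
Wulff-Nilsen~\cite{CDW17}. We follow Charalampopoulos et
al.~\cite{CGLMPWW23} in locating a vertex in a Voronoi diagram by a few
recursive queries. Their point location uses the planar embedding, and
each of their levels takes $\Omega(n)$ words. Abboud et
al.~\cite{AGMW18} showed that unit lengths make the metric of an
undirected planar graph compressible, with polynomial query time.

Li and Parter~\cite{LP19} bounded the number of distance patterns by
VC-dimension. Fredslund-Hansen, Mozes, and Wulff-Nilsen~\cite{FMW21}
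used such patterns in an oracle, and the method was extended to
minor-free directed graphs in~\cite{LW24,KZ25}. Patterns on a vertex
set are few when its vertices are mutually close. In a directed graph,
the distances from two adjacent vertices to a common target may differ
by $\Omega(n)$, so this is not enough for us. We also borrow the
sampling of Clarkson and Shor~\cite{CS89}, the layering of
Thorup~\cite{Thorup04}, a crossing argument of Biswal, Lee, and
Rao~\cite{BLR10}, and the notion of tropical rank~\cite{DSS05}.

\paragraph{Technical overview}
A region with $k^2$ edges has about $k$ boundary vertices. Storing a
Voronoi diagram with $k$ sites for each of them costs as many words as
the region has edges. We must save more than a polylogarithmic factor
on this. At the same time, a query may make only polylogarithmically
many recursive calls per level. We use three ideas.
\begin{itemize}
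\item Separators are built from small connected \emph{tiles}. The
distances from a tile to a target are the minimum of $O(1)$ shifted
\emph{templates}, and templates are shared by many targets
(Lemma~\ref{lemma:templates}). The Voronoi diagrams of the templates
are therefore shared too.
\item For each target, much fewer than $k$ bits suffice to narrow the
best site down to $O(1)$ tiles (Lemma~\ref{lemma:coarse}). This relies
on a point-location method that needs no embedding
(Lemma~\ref{lemma:locator}).
\item The oracle runs on an auxiliary graph obtained from the graph
minor structure theorem, and that graph is too large to store. We
replace its tiny pieces by representatives having the same boundary
distances and the same effect on clique minors. By
Lemma~\ref{lemma:templates} and a theorem of Baste, Sau, and
Thilikos~\cite{BST23}, the result fits in $o(n)$ bits.
\end{itemize}

\paragraph{Computation model and road-map}
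We use the word RAM with $\Theta(\log n)$-bit words. Tables are sorted
arrays. Constants may depend on $h$, $n$ is large, and we omit
inessential roundings. All constructions below take deterministic
polynomial time.

For a constant $t$, an $m$-vertex $K_t$-minor-free graph has $O(m)$
edges~\cite{Mader67}. It also has a balanced separator of
$O(\sqrt m)$ vertices for any vertex weights~\cite{AST90}. We use
three standard consequences.
\begin{itemize}
\item Deleting $O(\rho\sqrt m)$ suitable vertices leaves components
with at most a $1/\rho$ fraction of the weight each.
\item Deleting $O(m/\sqrt r)$ suitable vertices leaves components with
at most $r$ vertices each.
\item There is an \emph{$r$-division}~\cite{Frederickson87}. This is a
cover of the graph by $O(1+m/r)$ subgraphs, called regions. Each region
has at most $r$ vertices, $O(\sqrt r)$ of which are shared with other
regions.
\end{itemize}
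We also use \emph{greedy hitting sets}: $m$ sets, each holding at least
an $\epsilon$ fraction of the weight of a ground set, are hit by
$O(\epsilon^{-1}\log m)$ greedily chosen elements.

Section~\ref{section:2} introduces split graphs, tiles, and templates.
Section~\ref{section:3} handles point location.
Section~\ref{section:4} builds the oracle for a split graph.
Section~\ref{section:5} proves Theorem~\ref{theorem:main}.
Section~\ref{section:6} concludes the paper.

\section{Split graphs, tiles, and templates}
\label{section:2}
Section~\ref{subsection:2.1} defines the graphs on which the oracle
runs. Section~\ref{subsection:2.2} cuts them into tiles.
Section~\ref{subsection:2.3} compresses the distances from tiles.

\subsection{Split graphs}
\label{subsection:2.1}
A \emph{split graph} $H$ is a directed multigraph with positive integer
edge lengths and no isolated vertices, together with a linear order on
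the edge ends, called \emph{darts}, at each vertex. A \emph{link} joins
two consecutive darts of a vertex. Let $J(H)$ be the undirected graph
on the darts that is formed by the links and the edges of $H$. It has
maximum degree at most $3$, and each vertex of $H$ is a path of links
in it. We call $H$ \emph{$t$-split} if $J(H)$ has no $K_t$ minor.

Throughout \S\ref{section:2}--\S\ref{section:4}, $H$ is a $t$-split
graph with $O(n)$ edges of length at most $\log^2n$, where $t\ge4$ is a
constant. A set of vertices or edges stands for the set of its darts.
The words \emph{connected}, \emph{adjacent}, and \emph{disjoint} refer
to $J(H)$.

A \emph{zone} $Z$ is a set of edges, regarded as the split graph for
which $J(Z)$ is the induced subgraph of $J(H)$. Thus, a vertex of $H$
may break into several vertices of $Z$. Distances between darts are
those between their vertices. A \emph{port} of $Z$ is a link with
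exactly one end in $Z$, and this end is a \emph{gate} of $Z$.

\begin{theorem}
\label{theorem:core}
Suppose that the darts of $H$ have $O(\log n)$-bit names, and that one
\emph{access} returns the neighbors of a dart in $J(H)$ and the
direction and length of its edge. Let
$2^{\sqrt{\log n\log\log n}}\le\rho\le n$. There is a polynomial-time
computable $O(n/\rho)$-bit string with which, given a dart of each of
two vertices $u$ and $v$, it takes $\rho^{O(1)}$ time and accesses to
obtain $d_H(u,v)$ and the first edge of a shortest $uv$-path.
\end{theorem}

We prove Theorem~\ref{theorem:core} in \S\ref{section:4}. A plane
graph whose darts are ordered by the embedding is $5$-split. So, for
example, an unweighted directed plane graph has an index of
$O(n^{1-\epsilon})$ bits with $n^{O(\epsilon)}$ query time.

Fix an integer $C\ge2$, depending only on $t$, such that each simple
$a$-vertex minor of $J(H)$ has at most $Ca/2$ edges.

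\begin{lemma}
\label{lemma:sparse}
Consider $m$ disjoint connected sets of darts, called \emph{anchors}.
Let $\mathcal W$ be a family of connected sets, each disjoint from all
anchors and adjacent to at least $C$ of them. If the intersection graph
of $\mathcal W$ has an orientation of out-degree at most $d$, then
$|\mathcal W|\le(2d+1)m$.
\end{lemma}

\begin{proof}
The intersection graph is $(2d+1)$-colorable, so $\mathcal W$ has
$a\ge|\mathcal W|/(2d+1)$ disjoint members. Contracting them and the
anchors gives $Ca\le C(a+m)/2$. Hence $a\le m$.
\end{proof}

A \emph{Voronoi diagram} on a zone is given by a list of vertices,
called \emph{sites}, each site $s$ having a weight $w(s)$, and by a
fixed tie-breaking order of the sites. The \emph{value} of $s$ at $v$
is $d(v,s)+w(s)$. Site $s$ \emph{beats} $s'$ at $v$ if its value is
finite and is either smaller than that of $s'$, or equal with $s$
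earlier in the order. The triangle inequality gives the following
property.
\begin{enumerate}[label=\emph{M:},ref={M}]
\item\label{condition:M}
If $y$ is on a shortest $vs$-path and $s'$ beats $s$ at $y$, then $s'$
beats $s$ at $v$.
\end{enumerate}
The \emph{cell} of $s$ consists of the vertices that reach $s$ and at
which $s$ is best. By Property~\ref{condition:M}, it contains all
shortest paths from its vertices to $s$. Thus, cells are disjoint and
connected.

When a \emph{target} $x$ is fixed, we write $\omega(v)=d(v,x)$. A
vertex $y$ is \emph{tight} for $v$ if
$d(v,y)+\omega(y)=\omega(v)<\infty$.

\subsection{Tiles}
\label{subsection:2.2}
\begin{lemma}
\label{lemma:tiles}
Let $K$ be sufficiently large.
\begin{enumerate}[label=(\alph*)]
\item A connected zone with $m$ edges and $g$ ports can be partitioned
into $O(1+m/K+g/\sqrt K)$ connected zones, called \emph{tiles}, each
having at most $K$ edges and $O(\sqrt K)$ ports.
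\item Let $K=p^{22}$. Each tile can be partitioned into $O(p^4)$
connected zones, called \emph{groups}, that have $O(p^{13})$ ports in
total and each contain $O(p^7)$ gates of the tile. The groups can be
refined into $O(p^{10})$ connected \emph{subgroups}, each containing
$O(p)$ gates of the tile.
\end{enumerate}
\end{lemma}

\begin{proof}
Contract each edge of $H$ in $J(H)$ to a node. The nodes and links form
a $K_t$-minor-free graph of degree at most $4$. A connected subgraph
with $s$ nodes has a spanning tree whose fundamental cuts all have
$O(\sqrt s)$ links (cf.~\cite{Kolman24}). To obtain it, delete
$O(\sqrt s)$ links to leave components with at most $2s/3$ nodes,
recurse on the components, and join their trees. A fundamental cut then
consists of deleted links and at most one fundamental cut of a
component.

Suppose that the nodes have weights between $0$ and $4$, with total at
least $20$. At a centroid of the tree there is an edge leaving at least
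a fifth of the weight on each side. So we can \emph{bisect} a connected
zone of $s$ edges into two connected zones that are balanced in this
sense, by cutting at most $c_0\sqrt s$ links for a constant $c_0$.

(a) Bisect by size until each zone has at most $K$ edges. This leaves
$O(1+m/K)$ zones. The bisected zones with sizes in $(s,5s/4]$ are
disjoint, so $O(m/\sqrt K)$ links are cut in total. Then bisect by the
number of ports while a zone has more than $15c_0\sqrt K$ ports. Let the
potential of a zone be its number of ports minus $2c_0\sqrt K$. A
bisection does not increase the total potential, and each of its two
zones has potential at least $c_0\sqrt K$. So a zone with $g'$ ports
yields $O(1+g'/\sqrt K)$ tiles.

(b) Bisect the tile by size down to $p^{18}$ edges, which cuts
$O(p^{13})$ links. Then bisect by the number of gates of the tile down
to $p^7$ gates, which takes $O(p^4)$ cuts of $O(p^9)$ links each. This
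gives the groups. Continuing down to $p$ gates gives the subgroups.
\end{proof}

\subsection{Templates}
\label{subsection:2.3}
Let $A$ be a zone, and consider some pairwise disjoint tiles that are
disjoint from $A$. In this subsection $d=d_A$, a \emph{port} is a link
between one of these tiles and $A$, and we treat a port as the vertex
of $A$ at its end. A \emph{template} for a tile $B$ is a function from
the ports of $B$ to $\mathbb Z\cup\{\infty\}$. To \emph{shift} a
template is to add an integer to it. By Lemma~\ref{lemma:sparse} with
$d=0$,
\begin{equation}
\label{equation:few}
\text{given $m$ disjoint connected sets in $A$, at most $m$ tiles have
ports in $C$ or more of them.}
\end{equation}

\begin{lemma}
\label{lemma:templates}
There is a constant $c$ such that the following holds for $\tau\ge c$
and $\tau^c\le\kappa\le2^\tau$. Suppose that there are at most $\kappa$
ports, at most $\tau$ for each tile, and that the edges of $A$ have
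total length at most $\tau\kappa^2$. Let $X$ be a set of at most
$\kappa$ vertices of $A$. Then one can compute $O(\kappa^2/\tau)$
templates in total such that, for each $x\in X$ and each tile $B$, the
function $d(\cdot,x)$ on the ports of $B$ is the pointwise minimum of
$O(1)$ shifted templates. The finite values and the shifts are at most
$\tau\kappa^2$ in absolute value.
\end{lemma}

We prove Lemma~\ref{lemma:templates} using the next two lemmas, whose
short proofs are included for completeness. The first is the
VC-dimension argument of~\cite{LP19,LW24,KZ25}. The second is a known
fact on tropical rank~\cite{DSS05}.

\begin{lemma}
\label{lemma:vc}
Let $P$ be a set of vertices, $b_0$ a vertex, and $S$ a nonempty finite
set of integers. For each vertex $x$ reachable from $b_0$, define $f_x$
on $P$ by $f_x(b)=d(b,x)-d(b_0,x)$ if this number is in $S$, and by
$f_x(b)=\infty$ otherwise. There are $O((|P||S|)^t)$ distinct functions
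$f_x$.
\end{lemma}

\begin{proof}
The function $f_x$ is determined by the set of pairs $(b,\theta)$ with
$b\in P$, $\theta\in S\cup(S-1)$, and $d(b,x)-\theta\le d(b_0,x)$. By
the Sauer--Shelah lemma, it suffices to show that these sets do not
shatter $t$ pairs $(b_i,\theta_i)$. Suppose that they do. Consider the
Voronoi diagram of the reversed graph with sites $b_i$ and weights
$-\theta_i$. A vertex with trace $\{i\}$ is in the cell of $b_i$, so
this cell contains $b_i$.

At a vertex $x$ with trace $\{i,j\}$, both $b_i$ and $b_j$ beat all
other sites. Say that $x$ is in the cell of $b_i$. By
Property~\ref{condition:M}, a shortest $b_jx$-path lies in the cells of
$b_i$ and $b_j$. It meets both, so they are adjacent. The cells thus
form a $K_t$ minor, a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:kkm}
Let $M$ be a real matrix with $C$ rows. For $\lambda\in\mathbb R^C$,
say that row $i$ \emph{wins} if it is the unique minimizer of
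$\lambda_i+M_{i\sigma}$ in some column $\sigma$. Then there is a
$\lambda$ for which all rows win or no row wins.
\end{lemma}

\begin{proof}
Suppose that there is no $\lambda$ for which all rows win. Consider the
simplex $\lambda\ge0$, $\sum_i\lambda_i=N$ for a large $N$. It is
covered by the closed sets $F_i$ on which row $i$ does not win. On a
proper face, some coordinate is zero, so the row with the largest
coordinate does not win. Hence each face is covered by the sets $F_i$
of its corners. By the Knaster--Kuratowski--Mazurkiewicz lemma, the
$F_i$ have a common point.
\end{proof}

Since $C$ is constant, such a $\lambda$ can be found by enumerating the
faces of the arrangement of the hyperplanes
$\lambda_i+M_{i\sigma}=\lambda_j+M_{j\sigma}$.

\begin{proof}[Proof of Lemma~\ref{lemma:templates}]
We may declare $O(\kappa^2/\tau)$ pairs $(x,B)$ \emph{exceptional} and
give each its own template. For each other pair, it suffices to find
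$O(1)$ shifted templates that are all at least $\omega=d(\cdot,x)$, such
that each port reaching $x$ attains equality in one of them. Let
$D=\kappa\tau^3$. A pair $(b,x)$ of a port and a target is \emph{short}
if $d(b,x)\le D$, and \emph{long} if $D<d(b,x)<\infty$. The numbers $g$,
$\Lambda$, $\Delta_1$, and $\Delta_2$ below are constant powers of
$\tau$, chosen in this order. The constant $c$ is chosen last.

\emph{Step 1: long pairs.}
A shortest path of a long pair holds a $\tau^2/\kappa$ fraction of the
total length. So a greedy set $U$ of
$O(\kappa\tau^{-2}\log\kappa)=O(\kappa/\tau)$ vertices hits a shortest
path of each long pair. For each tile and each $u\in U$, take the
template $d(\cdot,u)$.

For $x\in X$, consider the Voronoi diagram whose sites are the vertices
of $U$ that reach $x$, with weights $\omega$. Declare $(x,B)$
exceptional if $B$ has ports in at least $C$ cells. By
\eqref{equation:few}, there are $O(\kappa/\tau)$ such tiles. For any
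other tile, the functions $d(\cdot,u)+\omega(u)$ of the cells containing
its ports handle all its long pairs.

\emph{Step 2: a few paths meet most short pairs.}
Perturb the lengths infinitesimally to make shortest paths unique, and
let $P(b,x)$ be the resulting shortest $bx$-path. We claim that, in any
family of at least $\kappa^2/\tau$ short pairs, the path of some pair
meets the paths of at least $\kappa^2/\tau^{O(1)}$ pairs of the family.

Pad the ports and the targets to $\kappa$ each with dummies. Choose
ports $b_1,\ldots,b_t$ and targets $x_1,\ldots,x_t$ uniformly and
independently. By convexity, all $t^2$ pairs $(b_i,x_j)$ are in the
family with probability at least $\tau^{-t^2}$. In this event,
$P(b_i,x_j)$ meets $P(b_{i'},x_{j'})$ for some $i\ne i'$ and $j\ne j'$.
Suppose not. Let $S_i$ consist of the vertices on at least two of the
paths from $b_i$, and let $S'_j$ consist of those on at least two of the
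paths to $x_j$. These sets are connected because shortest paths are
unique. A vertex of $S_i$ lies only on paths from $b_i$, and a vertex of
$S'_j$ lies only on paths to $x_j$. So the $2t$ sets are disjoint, and
the rest of $P(b_i,x_j)$ joins $S_i$ to $S'_j$ while avoiding the other
paths. This is a $K_{t,t}$ minor, which contains a $K_t$ minor.
Therefore, two independent random pairs are in the family and have
intersecting paths with probability at least $\tau^{-t^2}/t^4$. The
claim follows.

Applying the claim repeatedly, we choose at most $g$ paths, each of
length at most $D$, that meet $P(b,x)$ for all but $\kappa^2/\tau$ short
pairs. Declare $(x,B)$ exceptional if a short pair $(b,x)$ with $b$ a
port of $B$ is missed.

\emph{Step 3: clusters.}
The union of the chosen paths has $O(gD)$ vertices, degree at most $2g$,
and at most $g$ components. By cutting a spanning forest, partition it
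into $O(g+gD/\Lambda)$ connected \emph{clusters} of $O(g\Lambda)$
vertices each.

Along a chosen path, $\min\{d(\cdot,x),2D\}$ decreases by at most $D$ in
total, so its total variation is at most $4D$. Symmetrically, the same
holds for $\min\{d(b,\cdot),2D\}$. Call a cluster \emph{rough for $x$}
if the first function has two values on it that differ by more than
$\Delta_1$. Call it \emph{rough for $b$} if the second function has two
values on it that differ by more than $\Delta_2$. At most $4gD/\Delta_1$
clusters are rough for $x$, and at most $4gD/\Delta_2$ are rough for
$b$. Choose $\Delta_1$ so that the clusters that are rough for $x$ have
$O(\kappa/\tau)$ vertices in total. We will have $O(\kappa/\tau)$
clusters and $\Delta_1,\Delta_2<D$.

Fix $x$, and keep the clusters that have a vertex with $\omega\le D$.
Form the Voronoi diagram whose sites are the vertices of these clusters
that reach $x$, with weights $\omega$ and with ties going to the larger
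weight. Each site is in its own cell. All vertices of a kept cluster
that is not rough for $x$ are sites; merge their cells. We now have
$O(\kappa/\tau)$ disjoint connected cells. The sites of one cell lie in
one cluster, and their weights differ by at most $\Delta_1$. Declare
$(x,B)$ exceptional if $B$ has ports in at least $C$ cells, as
\eqref{equation:few} permits.

Suppose that $(x,B)$ is not exceptional and that $(b,x)$ is short for a
port $b$ of $B$. By Step~2 some site is tight for $b$. So the best site
$\sigma$ at $b$ satisfies
\begin{equation}
\label{equation:tight}
\omega(b)=d(b,\sigma)+\omega(\sigma)\le D.
\end{equation}

\emph{Step 4: sets of differences.}
For each tile $B$ and cluster $\Sigma$ we define a set $S(B,\Sigma)$ of
integers that does not depend on $x$, contains $0$, and is closed under
negation. It has the following property for each nonexceptional $(x,B)$.
\begin{enumerate}[label=\emph{S:},ref={S}]
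\item\label{condition:S}
Among any $C$ ports of $B$ that form short pairs with $x$ and lie in one
cell with sites in $\Sigma$, there are two whose $\omega$-values differ
by a member of $S(B,\Sigma)$.
\end{enumerate}
The \emph{rows} of $(B,\Sigma)$ are the ports of $B$ at distance at most
$D$ to some vertex of $\Sigma$. Let $M_{b\sigma}=d(b,\sigma)$ for rows
$b$ and $\sigma\in\Sigma$. If $\Sigma$ is rough for no port of $B$, then
$M$ is finite and the entries of a row differ by at most $\Delta_2$.
Call $(B,\Sigma)$ \emph{special} if $\Sigma$ is rough for a port of $B$,
or otherwise if some $C$ rows form a submatrix in which all rows win for
some $\lambda$. Call the other pairs \emph{ordinary}.

For a special pair, let $S(B,\Sigma)$ consist of $0$ and the finite
numbers $d(b,\sigma)-d(b',\sigma')+j$, where $b,b'$ are ports of $B$,
$\sigma,\sigma'\in\Sigma$, and $j$ is an integer with $|j|\le\Delta_1$.
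Property~\ref{condition:S} follows from~\eqref{equation:tight}.

For an ordinary pair, Lemma~\ref{lemma:kkm} gives, for each set $I$ of
$C$ rows, a vector $\lambda^I$ for which no row of $I$ wins. Let
$S(B,\Sigma)$ consist of $0$ and the integers among the differences
$\lambda^I_b-\lambda^I_{b'}$. It has $O(\tau^C)$ members. The ports in
Property~\ref{condition:S} form such a set $I$, and
$\omega(b)=\min_{\sigma\in\Sigma}(M_{b\sigma}+\omega(\sigma))$ holds for
each $b\in I$ by~\eqref{equation:tight}. Let $(b,\sigma)$ minimize
$\lambda^I_b+M_{b\sigma}+\omega(\sigma)$. Since $b$ does not win,
another row $b'\in I$ attains the same minimum in column $\sigma$. Thus
$\lambda^I_b+\omega(b)=\lambda^I_{b'}+\omega(b')$, which proves
Property~\ref{condition:S}.

\emph{Step 5: the templates.}
For each $(B,\Sigma)$ and each port $b_0$ of $B$, take as templates the
functions of Lemma~\ref{lemma:vc} on the ports of $B$ with
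$S=S(B,\Sigma)$. Let $(x,B)$ be nonexceptional, and consider one of the
fewer than $C$ cells containing ports of $B$. Let its sites lie in
$\Sigma$. Among the ports of $B$ in this cell that form short pairs with
$x$, choose a maximal set no two of whose $\omega$-values differ by a
member of $S(B,\Sigma)$. By Property~\ref{condition:S} it has fewer than
$C$ members. For each member $b_0$, the function $f_x+\omega(b_0)$
equals $\omega$ wherever it is finite. By maximality, these functions
handle all the short pairs of the cell.

\emph{Step 6: counting.}
An ordinary pair has at most $\tau^{c_1}$ templates, where $c_1$ depends
only on $t$. Choose $\Lambda$ so that there are $O(\kappa/\tau^{c_1+1})$
clusters. Then the ordinary pairs have $O(\kappa^2/\tau)$ templates.

A special pair has $(\tau g\Lambda\Delta_1)^{O(1)}$ templates. At most
$4\kappa gD/\Delta_2$ pairs are special by roughness. Choose $\Delta_2$
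so that these have $O(\kappa^2/\tau)$ templates.

Consider any other special pair. It has rows $b_1,\ldots,b_C$ and
columns $\sigma_1,\ldots,\sigma_C$ with
$\lambda_j+M_{jj}<\lambda_i+M_{ij}$ for all $i\ne j$, where
$M_{ij}=d(b_i,\sigma_j)$. So the integers $M_{ij}-M_{ii}$ sum to at
least $1$ over the arcs $(i,j)$ of each simple cycle on $[C]$. Hence the
difference constraints $w_i-w_j\le M_{ij}-M_{ii}-1/C$ for $i\ne j$ have
a solution in multiples of $1/C$ with $w_1=0$, and it satisfies
$|w_i|\le\Delta_2$. In the Voronoi diagram with sites $\sigma_i$ and
weights $w_i$, each $b_i$ is in the cell of $\sigma_i$. Each cluster has
$(g\Lambda\Delta_2)^{O(1)}$ such diagrams, and by~\eqref{equation:few}
each diagram arises from at most $C$ tiles. These pairs therefore have
$\kappa\tau^{O(1)}$ templates, which is at most $\kappa^2/\tau$ for
large $c$.
\end{proof}

\section{Point location}
\label{section:3}
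Section~\ref{subsection:3.1} finds the best site of a Voronoi diagram in
space nearly linear in the number of sites.
Section~\ref{subsection:3.2} finds it up to $O(1)$ groups in much less
space.

\subsection{Locating the best site}
\label{subsection:3.1}
Let $T_s$ be a tree of shortest paths to $s$ from all vertices that
reach $s$. A \emph{probe} to $T_s$ gives a dart $z$ of a vertex $v$ and
an integer $j$. It returns $d(v,s)$. If $0<j\le d(v,s)<\infty$, it also
returns the edge $yy'$ of the $vs$-path of $T_s$ with
$d(y',s)<j\le d(y,s)$. We say that this edge \emph{covers} $j$. In this
section a dart is always given with its \emph{position}, that is, its
vertex of $H$ and its rank in that vertex.

The \emph{lift} of a rooted tree consists of its edges and the links of
its vertices. It is a subtree of $J(H)$, rooted at the first dart of the
root. Let $y$ be a dart stored with $d(y,s)$. Two probes at $z$ decide
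whether $y$ is an ancestor of $z$ in the lift of $T_s$: they give the
darts at which the path from $z$ enters and leaves its vertex at
distance $d(y,s)$, if there is such a vertex, and we check that $y$ lies
between them.

Suppose that $m$ darts of a lift are marked. With the root and their
lowest common ancestors, they form a tree of bounded degree and $O(m)$
nodes. By splitting this tree recursively at balanced edges, we find the
lowest marked ancestor of $z$ with $O(\log n)$ ancestor tests and $O(m)$
words. In particular, if a lift is partitioned into $m$ subtrees, we can
find the one containing $z$.

\begin{lemma}
\label{lemma:locator}
The darts of a zone $A$ can be given $O(\log n)$-bit \emph{tags} such
that the following holds. For each Voronoi diagram on $A$ with $m$ sites
and polynomially bounded integer weights, and for any trees $T_s$ of its
sites, there is an $\tO(m)$-bit \emph{locator}. Given a dart $z$ and its
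tag, the locator finds the best site at $z$, or reports that no site is
reachable, using $\tO(1)$ time and $\tO(1)$ probes at $z$.
\end{lemma}

The proof uses the following partition lemma.

\begin{lemma}
\label{lemma:partition}
Let $\Phi$ be a rooted forest in $J(H)$ with $f$ trees. Let $Y_s$ be
vertex sets indexed by $m$ sites of a Voronoi diagram, such that each
vertex of $Y_s$ reaches $s$ and all its shortest paths to $s$ lie in
$Y_s$. Suppose that each path from a dart of $\Phi$ to its root meets at
most $q$ of these sets. Then $\Phi$ can be partitioned into $f+O(m/q)$
subtrees, called \emph{parts}, each meeting $O(q)$ of the sets.
\end{lemma}

\begin{proof}
Work bottom-up, and cut off a part as soon as it meets at least
$(4C+1)q$ sets. Since degrees are at most $3$, each part meets $O(q)$
sets. Let $a$ parts be cut off. At most $f$ parts remain.

Sample each site independently with probability $1/(2q)$. For a sampled
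$s$, let $Y'_s$ consist of the vertices of $Y_s$ at which $s$ is the best
sampled site. These sets are disjoint, and they are connected by
Property~\ref{condition:M}. For a part $P$ that was cut off, let $P'$
consist of its darts whose paths to the top of $P$ avoid all sampled
sets $Y_s$. The sets $P'$ are connected and disjoint from the sets
$Y'_s$.

At least $4Cq$ sets $Y_s$ meet $P$ but miss its top. For each of them,
fix a highest dart $z$ of $P\cap Y_s$. With probability at least
$1/(4q)$, $Y_s$ is sampled and no other set meeting the path from $z$ to
the root is. Then $z\in Y'_s$ and the parent of $z$ is in $P'$. Contract
the nonempty sets $P'$ and $Y'_s$ and count edges in expectation. We get
$Ca\le\frac C2(a+\frac m{2q})$, so $a\le m/(2q)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:locator}]
Let $q$ be a large constant times $\log n$. Greedy hitting sets give a
chain $\varnothing=R_0\subseteq\cdots\subseteq R_\ell$ with
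$\ell=O(\log n)$, where $R_\ell$ holds all sites and $R_i$ contains one
of the best $q$ sites of $R_{i+1}$ at each vertex that reaches at least
$q$ of them. Given the best site of $R_i$ at $z$, we find that of
$R_{i+1}$.

For $s\in R_{i+1}\setminus R_i$, let $Y_s$ consist of the vertices that
reach $s$ and at which $s$ beats all of $R_i$. Each vertex is in fewer
than $q$ of these sets. It suffices to list $O(q)$ sites that include
each $s$ with $z\in Y_s$, and to compare their values by probes.

Suppose first that $z$ reaches a site of $R_i$. Let $\Phi$ consist of the
lifts of the trees $T_s$ with $s\in R_i$, each restricted to the cell of
$s$ in the diagram of $R_i$. By Property~\ref{condition:M}, a set $Y_s$
that meets the path from a dart to its root contains that dart. So
Lemma~\ref{lemma:partition} applies. Store with each part the sites whose
sets it meets. We know the tree containing $z$, so we can find its part.

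Suppose now that $z$ reaches no site of $R_i$. Shrink each $Y_s$ to its
vertices that reach no site of $R_i$. We use the layering of
Thorup~\cite{Thorup04}. In each component of $A$, let layer $0$ consist
of the vertices that reach a fixed root. For odd (respectively, even)
$j\ge1$, let layer $j$ consist of the new vertices that are reachable
from (respectively, that reach) the earlier layers. Each directed path
lies in two consecutive layers. There is a spanning tree in which each
path to the root meets each layer in at most one directed path. The tag
of a dart is its component, its layer, and its preorder number in the
lift of this tree.

If $z$ is in layer $j$, then only sites in layers $j-1,j,j+1$ matter.
Their sets $Y_s$ lie in five layers. On a directed path, the first vertex
that reaches no site of $R_i$ belongs to all sets $Y_s$ that the path
meets. So a path to the root meets at most $5q$ of these sets. Apply
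Lemma~\ref{lemma:partition} to the lifted spanning tree, separately for
each component and each $j$ having such a site. Each site is used at most
three times, and the preorder numbers answer the ancestor tests.
\end{proof}

\subsection{Locating the best group}
\label{subsection:3.2}
Let $p\ge\log n$, and let tiles, groups, and subgroups be as in
Lemma~\ref{lemma:tiles} with $K=p^{22}$. Let $Z$ be a union of tiles,
$F$ a set of its tiles called the \emph{frame}, and $X$ a set of vertices
of $Z$ called \emph{targets}. Let $k\ge\max\{|X|,p^{11}|F|,p^{11}\}$. In
this subsection $d=d_Z$, and groups and subgroups are those of the frame.
There are $O(k/p^7)$ groups and $O(k/p)$ subgroups.

A \emph{frame gate} is a gate of a tile of $F$. A \emph{terminal} is a
vertex of $Z$ that contains a frame gate. Let $Z^\circ$ be the zone
obtained from $Z$ by deleting the frame. Each vertex of $Z^\circ$ is
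either a nonterminal vertex of $Z$ or a piece of a terminal. In the
second case we call it a \emph{stub}. Each stub is linked to a frame
gate. We \emph{assign} it to one such gate, and thereby to a group and a
tile. There are $O(k)$ frame gates, terminals, and stubs.

A \emph{ranking} for a target $x$ compares all vertices of $Z$ as sites.
The weight of $y$ is $\omega(y)$, where $\infty$ is replaced by a fixed
integer exceeding the total length of $Z$. We require the tie-breaking
order to satisfy the following condition.
\begin{enumerate}[label=\emph{N:},ref={N}]
\item\label{condition:N}
Each vertex $y\ne b$ on a shortest $vb$-path beats $b$ at $v$.
\end{enumerate}
The value of such a $y$ is at most that of $b$, with equality only if $b$
is tight for $y$. So Condition~\ref{condition:N} holds if each vertex
precedes the other vertices that are tight for it.

Fix a ranking for each target. For a given target, let $b(v)$ be the best
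terminal at $v$, if $v$ reaches a terminal. By
Condition~\ref{condition:N}, $b(v)=v$ for a terminal $v$, and shortest
paths from $v$ to $b(v)$ contain no other terminal. For a nonterminal
vertex $v$ of $Z^\circ$, these paths lie in $Z^\circ$. Let $s(v)$ be the
stub $s\subseteq b(v)$ of least name with $d_{Z^\circ}(v,s)=d(v,b(v))$.

\begin{lemma}
\label{lemma:coarse}
There is a set of $\tO(k/p)$ terminals and targets, called \emph{hubs},
with the following properties.
\begin{enumerate}[label=\emph{H\arabic*:},ref={H\arabic*}]
\item\label{condition:H1}
Each terminal with more than $p$ frame gates is a hub.
\item\label{condition:H2}
For each target and each vertex $v$, fewer than $p$ terminals are
reachable from $v$ and beat all hubs at $v$.
\item\label{condition:H3}
For any trees $T_y$ of the hubs $y$, there are sets $E_x$ of stubs with
$\sum_{x\in X}|E_x|=\tO(k^2/p)$, and there is an $\tO(k^2/p)$-bit
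structure for the following query. Given a target $x$ and a tagged dart
$z$ of a nonterminal vertex $v$ of $Z^\circ$, it outputs $O(1)$ groups,
using $\tO(1)$ time and $\tO(1)$ probes at $z$ to the trees of hubs. If
$b(v)$ reaches $x$ and beats all hubs at $v$, then $s(v)$ is in $E_x$ or
is assigned to an output group.
\end{enumerate}
\end{lemma}

A terminal that beats all hubs is, in particular, not a hub.

\begin{proof}
Take as hubs the $O(k/p)$ terminals required by
Condition~\ref{condition:H1}, and a greedy hitting set for the sets of
$p$ best terminals over all targets and vertices. This gives
Condition~\ref{condition:H2}. Add $O(p\log n)$ targets so that each
terminal that reaches at least $k/p$ targets reaches a hub. Put into
$E_x$ the stubs of the terminals that reach $x$ but no hub. This adds
$O(k^2/p)$ stubs in total.

For each hub $y$, mark all frame gates in the lift of $T_y$. This takes
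$\tO(k^2/p)$ bits in total. It lets us find the first frame dart on the
path from $z$ to the root of the lift.

Fix $x$. Store a locator for the Voronoi diagram of the hubs under the
ranking. Let $\Phi$ consist of the lifts of the trees of the hubs, each
restricted to its cell. For each nonhub terminal $b$, let $Y_b$ consist
of the vertices that reach $b$ and at which $b$ beats all hubs. By
Property~\ref{condition:M} and Condition~\ref{condition:H2},
Lemma~\ref{lemma:partition} cuts $\Phi$ into $\tO(k/p)$ parts, each
meeting $O(p)$ sets $Y_b$.

For each stub $s$ of a nonhub terminal $b$, let the \emph{territory} of
$s$ consist of $s$ and the nonterminal vertices $v\in Y_b$ of $Z^\circ$
with $s(v)=s$. The territories are disjoint subsets of $Z^\circ$. Each is
connected, since it contains the shortest paths in $Z^\circ$ from its
vertices to its stub. The territory of $s$ lies in $Y_b$. By
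Condition~\ref{condition:H1}, each part meets $O(p^2)$ territories.

An \emph{atom} is a component obtained from a part by deleting its frame
darts. The top of an atom is either the top of its part or a child of a
frame gate. Each atom of the first kind forms a \emph{unit}. Each
subgroup also forms a unit, together with the $O(p)$ atoms of the second
kind that hang from its gates. There are $\tO(k/p)$ units. They are
disjoint and connected, and each meets $O(p^3)$ territories. Call a
territory \emph{wide} if it meets more than $p^3$ units. There are
$\tO(k/p)$ wide territories. Put their stubs into $E_x$.

Call a unit \emph{bad} if it meets nonwide territories whose stubs are
assigned to more than $C$ distinct groups. For each bad unit, choose $C$
of these territories assigned to distinct groups that are disjoint from
the unit. Let $W$ be their union with the unit. Make each group an anchor
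independently with probability $1/2$. With constant probability, $W$ is
disjoint from all anchors and adjacent to $C$ of them. If two of the sets
$W$ intersect, then a territory of one meets the unit of the other. This
orients their intersection graph with out-degree at most $Cp^3$. By
Lemma~\ref{lemma:sparse}, there are $O(p^3\cdot k/p^7)$ bad units. They
meet $O(k/p)$ territories. Put the stubs of these into $E_x$ too.

With each unit that is not bad, store the at most $C$ groups of the
nonwide territories that it meets. The data of $x$ take $\tO(k/p)$ bits.

A query finds the best hub $y$ at $z$, the part containing $z$, and the
first frame dart above $z$ in the lift of $T_y$. The unit containing $z$
is that of the top atom of the part or that of the subgroup of this dart.
We output the groups stored with both. Assume the hypothesis of
Condition~\ref{condition:H3} and $s(v)\notin E_x$. Then $b(v)$ reaches a
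hub, so $y$ exists. The unit of $z$ meets the territory of $s(v)$. This
territory is not wide and the unit is not bad, so the group of $s(v)$ is
output.
\end{proof}

\section{The oracle for a split graph}
\label{section:4}
This section proves Theorem~\ref{theorem:core}.
Section~\ref{subsection:4.1} decomposes $H$ recursively.
Section~\ref{subsection:4.2} supports probes inside a zone of the
decomposition. Section~\ref{subsection:4.3} supports probes in the whole
graph. Section~\ref{subsection:4.4} answers a query.

\subsection{The decomposition}
\label{subsection:4.1}
Let $p$ be a sufficiently large constant power of $\rho$, let
$K=p^{22}$, and let $r$ be a sufficiently large constant power of $p$. A
query in a component with at most $K$ edges is answered by exploring that
component, so we disregard such components. Lemma~\ref{lemma:tiles}
partitions the rest into $O(n/K)$ tiles. Let $\Gamma$ be the adjacency
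graph of the tiles. It is a minor of $J(H)$.

Let $m_j=|V(\Gamma)|\cdot(3/\rho)^j$. We build a tree whose nodes at
depth $j$ are pairs $(Y,I)$ of sets of tiles with $I\subseteq Y$,
$|Y|\le m_j$, and $|I|\le\rho^2\sqrt{m_j}$. The root is
$(V(\Gamma),\varnothing)$. A node is a leaf if $m_j\le r$.

Otherwise, choose a set $S\subseteq Y$ of $O(\rho\sqrt{m_j})$ tiles such
that each component of $\Gamma[Y]-S$ has at most $|Y|/\rho$ tiles, at
most $|I|/\rho$ of them in $I$. Pack the components into $O(\rho)$ sets
$Q$ that obey twice these bounds. Each $Q$ gives the child
$(Q\cup S,(Q\cap I)\cup S)$. Since $m_j>r$ and $\rho$ is large, the child
obeys the bounds for depth $j+1$.

We identify a node with its zone $Z=Y\setminus I$. The \emph{frame} of a
nonleaf $Z$ is $S\setminus I$. The children of $Z$ are pairwise
nonadjacent and partition the rest of $Z$. Let $\partial Z$ consist of
the tiles outside $Z$ that are adjacent to $Z$. By induction,
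$\partial Z\subseteq I$, and each tile of $I$ is in the frame of a proper
ancestor of $Z$. Leaves and frame tiles are called \emph{basic} zones.
They partition $H$ and have $p^{O(1)}$ edges each.

The height of the tree is $L=O(\log n/\log\rho)=O(\log\rho)$, and it has
at most $2^{O(j)}m_0/m_j$ nodes at depth $j$. For a nonleaf $Z$ at depth
$j$, let $k_Z=p^{11}\rho^3\sqrt{m_j}$. This bounds the total number of
ports of the tiles in $S\cup I$, and $k_Z^2$ bounds the total length of
$Z$. We have
\begin{equation}
\label{equation:space}
\sum_Zk_Z^2\le2^{O(L)}\rho^6Km_0=n\rho^{O(1)},
\end{equation}
where the exponent does not depend on $p$. We will store $\tO(k_Z^2/p)$
bits for each nonleaf $Z$, and hence $O(n/\rho)$ bits in total. We choose
$r$ so large that Lemma~\ref{lemma:templates} applies with
$\kappa=\Theta(k_Z)$ and $\tau=p^{26}$.

We list the tiles of each leaf. For each tile we store a dart and the
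zones containing it. For each of the $O(n/\sqrt K)$ gates of tiles, we
store its ports, tile, group, subgroup, and position. We also store its
tag and the name of its vertex in each of the $O(L)$ zones containing it.
All this takes $O(n/\rho)$ bits. A search that crosses no port decodes the
tile of any dart, and so gives its position, in $p^{O(1)}$ time. All
probes below are made at gates of tiles, so their tags are available.

\subsection{Probes inside a zone}
\label{subsection:4.2}
For each zone $Z$ of the decomposition and each of its \emph{targets}
$x$, we define a tree $T_{Z,x}$ of shortest paths to $x$ in $Z$ and
support probes to it. In a basic zone, every vertex is a target, and the
tree is computed at query time by a fixed run of Dijkstra's algorithm.

Let $Z$ be a nonleaf with frame $F$, and let $k=k_Z$. We use the terms of
\S\ref{subsection:3.2}. The targets of $Z$ are its terminals and its
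vertices that contain a gate of $Z$. The \emph{sides} of $Z$ are its
children and its frame tiles. A stub, or a target that is not a terminal,
is a target of the child containing it. We store, for each terminal, its
frame gates and the vertices of sides that it contains. Rankings break
ties by larger weight and then by name, which ensures
Condition~\ref{condition:N}. Let the hubs be those of
Lemma~\ref{lemma:coarse}.

\paragraph{The trees}
Fix a target $x$ and a vertex $v\ne x$ that reaches $x$. Let $b$ be the
best terminal other than $v$ that is tight for $v$, or $b=x$ if there is
none. A shortest $vb$-path has no terminal in its interior, so it lies in
one side. Consider the pairs $(s,v')$ of vertices of a common side $A$
with $s\subseteq b$, $v'\subseteq v$, and $d_A(v',s)=d_Z(v,b)$. The
lexicographically first one is the \emph{step} of $v$. If $v$ is a
nonterminal vertex of $Z^\circ$ with a tight terminal, then $s=s(v)$.

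In the \emph{plain tree} of $x$, the vertex $v$ takes the edge that $v'$
takes in $T_{A,s}$. Each interior vertex of the $v's$-path of $T_{A,s}$
is a nonterminal with the same $b$ and $s$. So the plain tree contains
this entire path.

If $x$ is a hub, let $T_{Z,x}$ be the plain tree. Otherwise, call $v$
\emph{free} if it reaches $x$ and no hub is tight for it. If some hub is
tight for $v$, let $y(v)$ be the tight hub that is least by weight and
then by name. If $y(v)$ exists and differs from $v$, then $v$ takes its
edge in $T_{Z,y(v)}$, and the head of this edge has the same $y(v)$. All
other vertices take their edges in the plain tree. Thus, the path from a
nonfree $v$ follows $T_{Z,y(v)}$ to $y(v)$ and then follows the plain tree
through free vertices. By Condition~\ref{condition:H2}, fewer than $p$
terminals are tight for a free vertex. By Condition~\ref{condition:H1},
each of them has at most $p$ frame gates.

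\paragraph{Probes for a hub}
For a hub $x$, store the weight and the step of each terminal, with jump
pointers along the plain tree. For each child, store a locator whose sites
are its stubs that reach $x$. Here and below, stubs are ordered by larger
weight, then by terminal name, and then by stub name. This takes $\tO(k)$
bits per hub.

Consider a probe at $v$. If $v$ is not a terminal, then it lies in a
child, because it contains a gate of a tile. Its step is given by the
locator, unless $x$ is a nonterminal in the same child and is strictly
closer inside that child. The jump pointers then find the step whose path
covers $j$. One probe in the side of that step finds the edge.

\paragraph{Weights for the other targets}
We claim that there are $O(k^2/p^{12})$ functions, each defined on the
gates of one frame tile, with the following property. For each nonhub
target $x$ and each $B\in F$, the minimum of $O(1)$ of them, suitably
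shifted, is at least $\omega$ on the gates of $B$ and equals $\omega$ on
the gates of free terminals. We call these functions templates too.

Fix a dart $x^*$ of $x$. For each gate of $B$ in a free terminal, fix a
shortest path from it to $x^*$, viewed in $J(Z)$. Each such path meets at
most $p^2$ frame tiles, so together they meet $O(p^{13})$. Color the frame
tiles with $p^{14}$ colors. Call $(x,B)$ \emph{spoiled} if $x^*\in B$ or if
one of these paths meets another frame tile of the color of $B$. A random
coloring spoils $O(k+k|F|/p)=O(k^2/p^{12})$ pairs in expectation, and
conditional expectations find such a coloring. Each spoiled pair gets its
own template.

For each color, let $A$ be $Z$ without the frame tiles of that color.
Apply Lemma~\ref{lemma:templates} to $A$, these tiles, and the vertices of
$A$ that contain the darts $x^*$. This gives $O(p^{14}\cdot k^2/p^{26})$
templates in total. Replace each template $f$ for $B$ by the function
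$g\mapsto\min_a(d_Z(g,a)+f(a))$ on the gates $g$ of $B$, where $a$ ranges
over the ports between $B$ and $A$. This operation commutes with shifts
and minima. So for $(x,B)$ we obtain $\min_a(d_Z(g,a)+d_A(a,x^*))$, which
is at least $\omega(g)$. Suppose that $(x,B)$ is not spoiled and that $g$
is in a free terminal. Then the fixed path from $g$ stays in $A$ after it
leaves $B$ for the last time, so equality holds. The claim is proved.

We store the templates, and the references and shifts of each pair
$(x,B)$. For each template for $B$ and each child, we store a locator
whose sites are the stubs of that child assigned to $B$. Each stub is
weighted by the template at its gate, and is omitted if that value is
infinite. Shifting the template does not change this diagram. Each
template takes $\tO(p^{11})$ bits with its locators, so the total is
$\tO(k^2/p)$.

\paragraph{Steps for the other targets}
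We store the steps of the hubs explicitly. We show that $\tO(k^2/p)$
further bits give the step of any free terminal in $p^{O(1)}$ time without
probes. First, Lemma~\ref{lemma:templates} for $Z^\circ$ and $F$ gives a
table of the distances in $Z^\circ$ from all stubs to all stubs and all
nonterminal targets.

Fix $x$. For $B\in F$, let $B^+$ consist of $B$, the stubs assigned to
$B$, and the nonterminal vertices of $Z^\circ$ whose steps end at these
stubs. The sets $B^+$ are disjoint and connected. Suppose that a terminal
has the step $(s,v')$ in a child, where $s$ and $v'$ are stubs assigned to
$B$ and $B'$. Then $B^+$ and $(B')^+$ are equal or adjacent. So only
$O(|F|)$ pairs $(B,B')$ occur. With each $B'$ we store the list of its
$O(p^{11})$ tiles $B$.

A free terminal $v$ contains $O(p)$ vertices $v'$ of sides. For each $v'$
in a frame tile, we try all $s$ in that tile that contain a frame gate.
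For each stub $v'$, we try all stubs assigned to the tiles in the list of
its tile. The templates give $\omega(v)$ exactly. They give upper bounds
on the weights of the candidates, and these are exact for tight terminals,
which are free. So we recognize the candidates that lie on shortest paths
and select the step among them. If there is none, the step ends at $x$ and
is found from the table.

\paragraph{Probes for the other targets}
For a nonhub $x$, we also store the weights of the hubs, a locator for the
hubs that reach $x$ in the order defining $y(v)$, and the structure of
Condition~\ref{condition:H3}. For each child, we store a locator for its
stubs in $E_x$ that reach $x$, with their exact weights. A probe at $v$
computes three upper bounds on $\omega(v)$.
\begin{enumerate}
\item The first is the value of the best hub.
\item If $v$ is a terminal, the second is the template value at one of its
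frame gates. Otherwise, we obtain $O(1)$ groups from
Condition~\ref{condition:H3}. In the child containing $v$, we query the
locator of $E_x$ and the locators of the $O(1)$ templates that $x$ uses on
the tiles of these groups. The second bound is the value of the best stub
found, after applying the shifts.
\item The third is the distance from $v$ to $x$ inside a child, if both are
nonterminals of that child.
\end{enumerate}
If a hub is tight for $v$, then the first bound is exact and gives $y(v)$.
Otherwise, let $v$ be free. If $v$ is a terminal, then the second bound is
exact. If $v$ is a nonterminal with a tight terminal, then $b(v)$ is free
and beats all hubs at $v$. So $s(v)$ appears with its exact weight in a
queried diagram. Any other stub of the same value is tight and has its
exact weight too, so $s(v)$ is the best stub found. If $v$ has no tight
terminal, then the third bound is exact.

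Thus, the least bound is $\omega(v)$, and the first bound that attains it
identifies the initial portion of the path of $v$. The rest consists of at
most $p+1$ steps, which we compute one after another. One more probe, to
the tree of a hub or in a side, finds the edge covering $j$.

\subsection{Probes in the whole graph}
\label{subsection:4.3}
A vertex of $H$ is \emph{major} if it contains a gate of a tile in some
frame. We assign it to a highest zone whose frame has such a tile. For each
major $x$, we define a tree $T_x$ of shortest paths to $x$ in $H$ and
support probes to it. For the root $Z$, let $T_x=T_{Z,x}$.

Let $Z$ be another nonleaf, and let $k=k_Z$. We now use the terms of
\S\ref{subsection:3.2} for the zone $H$ and the frame $\partial Z$, with the
vertices assigned to $Z$ as targets. The terminals are major vertices
assigned to higher zones. A target $x$ is not such a terminal. So it lies
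entirely in $Z$, and $T_{Z,x}$ is defined.

\paragraph{The trees}
Fix $x$, and let $\omega=d_H(\cdot,x)$. Regard the ports $a$ of $Z$ with
$w(a)=d_Z(a,x)<\infty$ as sites in $H$ with weights $w(a)$. Break ties by
\emph{smaller} weight and then by name. If the best port at $v$ has value
$\omega(v)<\infty$, call it $a(v)$. Let the \emph{basin} of $a$ consist of
the vertices $v$ with $a(v)=a$. A vertex that reaches $x$ and is in no
basin is \emph{inner}.

If a shortest $vx$-path contains a terminal, then it runs in $Z$ after its
last terminal, so $a(v)$ exists. Hence an inner vertex has no tight
terminal. Its shortest paths to $x$ lie in $Z$ and consist of inner
vertices. An inner vertex takes its edge in $T_{Z,x}$.

A nonempty basin of $a$ contains the vertex $y$ of $H$ that contains $a$,
and it contains all shortest paths from its vertices to $y$. Its vertices
other than $y$ take their edges in $T_y$. The vertex $y$ takes the first
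edge of the path from $a$ in $T_{Z,x}$. The head of this edge is inner,
since otherwise its port would beat $a$ at $y$ by having smaller weight.
This defines $T_x$.

To answer a probe at $v$, it suffices to find $O(1)$ ports with upper
bounds on their weights that include $a(v)$ with its exact weight whenever
$a(v)$ exists. We compare the best of them with the distance to $x$ in $Z$,
if the probed dart is in $Z$. This tells us whether $v$ is inner and
otherwise gives $a(v)$. One more probe to $T_y$ or $T_{Z,x}$ finds the edge
covering $j$.

Rank vertices of equal value first by $a(\cdot)$ in the order of the ports,
with undefined last, then by larger weight, and then by name. If $b$ is
tight for $y$, then $a(y)$ is no later than $a(b)$. So
Condition~\ref{condition:N} holds, and Lemma~\ref{lemma:coarse} provides
hubs. For a target that is a hub, we store a locator for all ports. Let $x$
be any other target.

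\paragraph{From groups to tiles}
We claim that there are a set $P_x$ of $O(k/p)$ ports and, for each group, a
list of $O(1)$ tiles with the following property. If a terminal $b$ contains
a frame gate of the group and $a(b)$ exists, then $a(b)$ is in $P_x$ or is a
port of a listed tile.

Consider the lift of $T_x$ restricted to the inner vertices. For each
nonempty basin, label the dart at which $T_x$ enters this lift from the
basin with the tile of $\partial Z$ that has the port of the basin. Cut the
lift bottom-up into \emph{stems}, closing a stem as soon as it has at least
$C$ distinct labels. Each stem has $O(1)$ labels. Extend each tile of
$\partial Z$ by the vertices of $Z$ at those of its ports whose basins are
nonempty. The extended tiles are disjoint and connected, and they avoid the
stems. With them as anchors, Lemma~\ref{lemma:sparse} shows that there are
at most $|\partial Z|+1=O(k/p^{11})$ stems. Each nonempty basin is
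adjacent to the stem that it enters.

A basin is connected and has a dart in $Z$. So if it meets a group, it
contains a port of that group. By Lemma~\ref{lemma:tiles}(b), the groups
have $O(kp^2)$ ports in total. Thus $O(k/p)$ basins meet more than $p^3$
groups. Put their ports into $P_x$.

Call a group \emph{bad} if its frame gates lie in remaining basins that
enter at least $C$ distinct stems. For each bad group, take its union with
$C$ such basins. These unions are connected and avoid the stems. Their
intersection graph has an orientation of out-degree at most $Cp^3$. With
the stems as anchors, Lemma~\ref{lemma:sparse} shows that there are
$O(k/p^8)$ bad groups. They contain $O(k/p)$ frame gates. Put the ports of
the basins containing these gates into $P_x$. For each other group, list
the labels of the fewer than $C$ stems in question. This proves the claim.

\paragraph{Probes}
Add to $P_x$ the port $a(y)$, if it exists, for each hub $y$ and for each
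terminal $y$ with a stub in $E_x$. Store a locator for $P_x$ with exact
weights. Apply Lemma~\ref{lemma:templates} to $Z$ and $\partial Z$, and
store a locator in $H$ for each template. With the lists, the references to
templates, and the structure of Condition~\ref{condition:H3}, this takes
$\tO(k^2/p)$ bits over all targets.

Consider a probe at $v$. If $v$ is a terminal, we look up a group containing
one of its frame gates. Otherwise, we obtain $O(1)$ groups from
Condition~\ref{condition:H3}. We query the locator of $P_x$ and those of the
templates that $x$ uses on the tiles listed with these groups.

Suppose that $a(v)$ exists. The terminal containing $a(v)$ is tight for $v$,
and no vertex that is tight for $v$ has an earlier port. So $b(v)$ is tight
for $v$ with $a(b(v))=a(v)$, and the same holds for any hub that is at least
as good as $b(v)$ at $v$. If there is such a hub, or if $s(v)\in E_x$, then
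$a(v)\in P_x$. Otherwise, $b(v)$ contains a frame gate of one of our groups,
so $a(v)$ is in $P_x$ or is a port of a listed tile. In each case $a(v)$
appears with its exact weight in a queried diagram. No weight in that diagram
is too small, so its locator returns $a(v)$.

\subsection{Proving Theorem~\ref{theorem:core}}
\label{subsection:4.4}
The space bound follows from~\eqref{equation:space}. Each probe takes
$p^{O(1)}$ time besides $\log^{O(1)}n$ recursive probes. A probe of
\S\ref{subsection:4.3} recurses to a higher zone, to a probe of
\S\ref{subsection:4.2}, or from a nonhub to a hub of the same zone. A probe
of \S\ref{subsection:4.2} recurses to a side, or from a nonhub to a hub of the
same zone. So the recursion has depth $O(L)$, and a probe takes
\[
(\log n)^{O(\log n/\log\rho)}\cdot p^{O(1)}=\rho^{O(1)}
\]
time, because $\log^2\rho\ge\log n\log\log n$.

Let $B$ be the tile of the given dart of $u$, and let $A$ be the basic zone of
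the given dart of $v$. Either $B\subseteq A$ or they are disjoint. View a
shortest path between the two darts in $J(H)$. Either it stays in $A$, or it
first leaves $B$ at a gate $g$ and, no earlier, last enters $A$ through a port
$a$. The vertex containing $a$ is major. So $d_H(u,v)$ is the minimum of the
distance inside $A$ and the $p^{O(1)}$ numbers $d_B(u,g)+d_H(g,a)+d_A(a,v)$.
The middle terms are obtained by probes and the others by Dijkstra's
algorithm. The first of the three portions that has positive length gives the
first edge. \qed

\section{The encoding and query algorithms}
\label{section:5}
This section proves Theorem~\ref{theorem:main}.
Section~\ref{subsection:5.1} reduces distances in $G$ to distances in a split
graph $H$. Section~\ref{subsection:5.2} replaces $H$ by a split graph that
fits in $o(n)$ bits. Section~\ref{subsection:5.3} answers the queries.

Let $U$ consist of the vertices of $G$ of degree more than $\log^4n$, together
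with $O(n/\log^4n)$ vertices chosen so that each component of $G-U$ has at most
$\log^8n$ vertices. Then $|U|=O(n/\log^4n)$, and each component of $G-U$ has at
most $\log^{12}n$ neighbors.

\subsection{From $G$ to a split graph}
\label{subsection:5.1}
A \emph{vortex} is a graph with distinct \emph{perimeter} vertices
$x_1,\ldots,x_\ell$ and a path decomposition whose $i$-th bag contains $x_i$. A
graph is \emph{$\alpha$-almost embeddable} if it is the union of a graph $G_0$
embedded in a surface of Euler genus at most $\alpha$ and at most $\alpha$
disjoint vortices of width at most $\alpha$, subject to the following. Each
vortex meets $G_0$ exactly in its perimeter, and the perimeters lie in order on
the boundaries of disjoint discs that otherwise avoid $G_0$. Such a graph has
Hadwiger number bounded in terms of $\alpha$~\cite[Theorem~1.1]{JW13}.

The \emph{torso} of a bag of a tree decomposition is the subgraph induced by the
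bag, with its intersection with each adjacent bag made a clique. The graph minor
structure theorem~\cite{RS03} gives, for each $h$, an $\alpha$ such that each
graph of Hadwiger number at most $h$ has a tree decomposition in which each
torso is $\alpha$-almost embeddable after deleting at most $\alpha$
\emph{apices}. The decomposition and the embeddings can be computed in
polynomial time~\cite{GKR13}.

\begin{lemma}
\label{lemma:split}
If a simple directed graph is $\alpha$-almost embeddable, then its darts can be
ordered so that it is $t$-split, where $t$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
Draw opposite edges of $G_0$ side by side. Assign each vortex edge to a bag
containing both its ends. At each vertex, first list the darts of $G_0$ in the
order of the embedding, starting at the disc for a perimeter vertex. Then list
the vortex darts by the indices of their bags. Replacing each vertex of $G_0$ by
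the path of its darts in $G_0$ preserves the embedding. For a perimeter vertex,
the last of these darts can be put on the boundary of the disc.

For each vortex, form a sequence of darts as follows. For $i=1,\ldots,\ell$, take
the last dart of $x_i$ in $G_0$, if any, and then the two darts of each edge
assigned to bag $i$ consecutively. A gap of this sequence is crossed by at most
one edge, and by at most two links for each vertex of one bag. Put all darts of
the sequence on the boundary of the disc in this order. Let the bag of a dart
consist of itself and the earlier darts that have a neighbor at or after it. This
is a vortex of width $O(\alpha)$. So the graph on the darts is
$O(\alpha)$-almost embeddable and has bounded Hadwiger number.
\end{proof}

We process subgraphs $G'$ recursively, starting with $G'=G$. Take the above
decomposition of $G'$, and choose a bag $W$ such that each component $Q$ of $G'-W$
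has at most half the vertices of $G'$. Let $W'$ be $W$ without its apices. The
neighbors of $Q$ in $G'$ form a clique of the torso, so there are $O(1)$ of them.

For distinct $a,b\in W'$, consider the $ab$-paths of $G'$ that have no interior
vertex in $W$. If there is one, add to $H$ an edge $ab$ that represents a shortest
such path and has its length. These edges lie in the torso, so there are $O(|W|)$
of them and Lemma~\ref{lemma:split} applies to them. Then recurse on the
components $Q$.

The sets $W$ are disjoint. So $H$, without its isolated vertices, is a $t$-split
graph with $O(n)$ edges. Each component $Q$ accounts for $O(1)$ edges, each of
length at most $|Q|+1$. The components in the recursion with sizes in
$(2^i,2^{i+1}]$ are disjoint. Hence, for each $w\ge1$, only $O(n/w)$ edges are
longer than $w$.

Subdivide each edge into as few edges of length at most $\log^2n$ as possible. This
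subdivides $J(H)$ and adds $O(n/\log n)$ edges. Each new vertex represents a vertex
on the corresponding path of $G$. Now $O(n/\log n)$ edges are longer than $\log n$,
and the other edges have total length $O(n\log\log n)$.

Each $u\in U$ lies in $O(\log n)$ of the graphs $G'$. Its \emph{entries} in $G'$ are
$u$ itself if $u\in W'$, and the neighbors of $Q$ in $W'$ if $u$ is in a component
$Q$. Its \emph{contacts} are its entries and the apices of $W$, over all these $G'$.
For each contact $a$ of $u$, we store $d_G(u,a)$ and $d_G(a,u)$, and the neighbors of
$u$ on corresponding shortest paths. This takes $O(n/\log^2n)$ bits.

For $u,v\in U$, the distance $d_G(u,v)$ is the minimum of
\begin{equation}
\label{equation:contacts}
d_G(u,a)+d_H(a,b)+d_G(b,v)
\end{equation}
over the entries $a$ of $u$ and $b$ of $v$, and over the common contacts $a=b$, for
which the middle term is $0$. Indeed, each finite sum is the length of a walk of $G$.
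Conversely, take a shortest $uv$-path and the first $G'$ whose bag $W$ meets it. The
path lies in $G'$. If it contains an apex of $W$, then this apex is a common contact.
Otherwise, its first and last vertices in $W$ are entries of $u$ and $v$, and $H$ has a
walk between them that is no longer than this portion of the path.

\subsection{Storing the split graph in $o(n)$ bits}
\label{subsection:5.2}
Discard the components of $H$ that have no entry. There are $O(n/\log^3n)$ entries. By
Lemma~\ref{lemma:tiles}(a), partition $H$ into $O(n/\log^3n)$ connected \emph{blocks} of
at most $\log^6n$ edges each, with $O(n/\log^3n)$ ports in total. Choose one dart of each
entry that is a vertex of $H$. These darts and the gates of the blocks are the
\emph{pins}.

\begin{lemma}
\label{lemma:shrink}
There are a constant $\delta>0$ and a $t$-split graph $H'$ with $O(n)$ edges of length at
most $\log^2n$ that satisfy the following.
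\begin{enumerate}[label=(\alph*)]
\item $H'$ is obtained by changing the blocks of $H$, while keeping the pins, the links
between blocks, and the distances between the pins inside each block.
\item An $O(n/\log^\delta n)$-bit string supports an access to $H'$ in $\tO(1)$ time.
\end{enumerate}
\end{lemma}

By (a), the pins have the same distances in $H'$ as in $H$.

The proof uses the following theorem. A \emph{$b$-boundaried} graph is an undirected
graph with $b$ labeled vertices. Two of them are glued by identifying equally labeled
vertices. Call two $b$-boundaried graphs \emph{equivalent} if gluing any third one to each
of them yields a $K_t$ minor in both cases or in neither. Baste, Sau, and
Thilikos~\cite{BST23} proved that, for fixed $t$, each $K_t$-minor-free $b$-boundaried
graph is equivalent to one with $O(b+1)$ vertices. Hence these graphs fall into
$2^{O(b\log b)}$ classes for $b\ge2$. It also follows that equivalence can be tested by
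gluing only the $2^{O(b^2)}$ graphs with $O(b)$ vertices.

\begin{proof}[Proof of Lemma~\ref{lemma:shrink}]
In this proof, let $K=\log^{4\delta}n$ and $r=K^{2c}$, where $c\ge1$ is the constant of
Lemma~\ref{lemma:templates} and $\delta$ is so small that $Kr\le\sqrt{\log n}$. Partition
each block into tiles by Lemma~\ref{lemma:tiles}(a). This gives $O(n/K)$ tiles. Take an
$r$-division of the adjacency graph of the tiles of each block. This gives $O(n/(Kr))$
regions. The shared tiles have $O(n/\sqrt r)$ edges in total. The unshared tiles of a
region form a zone, called a \emph{gadget}.

A gadget is \emph{regular} if it has no pin, has no edge longer than $\log n$, and has
total length at most $K^2r$. The first two conditions fail for $O(n/\log n)$ gadgets. The
third fails for $O(n\log\log n/(K^2r))$ others. So only $O(n\log\log n/K)$ edges lie
outside the regular gadgets.

Let $A$ be a regular gadget. All its ports lead to the $O(\sqrt r)$ shared tiles of its
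region, so it has $b=O(\sqrt{Kr})$ ports. Number them tile by tile. The \emph{type} of $A$
consists of
\begin{itemize}
\item the number $b$,
\item the matrix of the distances in $A$ between its ports, and
\item the equivalence class of $J(A)$ with a pendant labeled vertex added for each port.
\end{itemize}
Apply Lemma~\ref{lemma:templates} to $A$ and the shared tiles, with the ports as targets,
$\tau=K$, and $\kappa=\Theta(\sqrt{Kr})$. The matrix is described by $O(\kappa^2/K)$
templates with $O(\sqrt K)$ values each, and by $O(\kappa\sqrt r)$ references and shifts.
This takes $O(r\sqrt K\log\log n)$ bits. The class takes $O(b\log b)$ bits. Hence there are
$2^{O(r\sqrt K\log\log n)}$ types.

For each type that occurs, put one gadget of that type into a code book. The code book has
$n^{o(1)}$ bits. Replace the regular gadgets, one at a time, by the code-book gadgets of
their types, attached through the correspondingly numbered ports. Each replacement keeps the
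graph on the darts $K_t$-minor-free, because the gadgets are equivalent and subdividing the
ports does not affect $K_t$ minors. Two ports belong to one vertex of a gadget exactly when
their distance is zero, so the links still form paths. The matrices are equal, so (a) holds.
The resulting $H'$ has $O(n)$ edges, since each gadget has at most $Kr$.

Each block of $H'$ has $\tO(1)$ edges. Name a dart by its block and its index in the block.
Describe a block by the types of its regular gadgets, its other edges, and its links that are
not inside a regular gadget. Each edge or link takes $O(\log\log n)$ bits. Over all blocks this
is $O(n\log\log n/\sqrt K)=O(n/\log^\delta n)$ bits. Pointers to the descriptions and a table of
the links between blocks take $O(n/\log^2n)$ bits. An access decodes one block and searches this
table.
\end{proof}

\subsection{Distances and shortest paths}
\label{subsection:5.3}
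The string $X_{\textit{dist}}$ contains $U$, the data of the contacts, the string of
Lemma~\ref{lemma:shrink}, and the string of Theorem~\ref{theorem:core} for $H'$ with
$\rho=2^{\sqrt{\log n\log\log n}}$. It lists the pins by block, with their names in $H'$ and the
vertices of $G$ that they represent, and it records the chosen pin of each entry. It also
contains one more table, described below.

\paragraph{Distances}
Search $G$ forward from $u$ and backward from $v$, without continuing from any vertex of $U$.
This reads $\tO(1)$ entries of the adjacency lists. If a shortest $uv$-path avoids $U$, then the
searches find its length. Otherwise, they find its first and last vertices in $U$, and the
lengths of the portions before and after them. Evaluating~\eqref{equation:contacts} for all
pairs of vertices of $U$ found takes $\tO(1)$ queries to Theorem~\ref{theorem:core}.

\paragraph{Shortest paths}
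Let $2\le d_G(u,v)<\infty$. It suffices to find a \emph{midpoint}, that is, an interior vertex
of some shortest $uv$-path, and to recurse on the two halves. Two distance queries test a
candidate. Call a vertex \emph{huge} if its degree exceeds $\log^{30}n$. If $u$ or $v$ is not
huge, we test its neighbors.

The last table stores a midpoint for each pair of huge vertices that has one and that either was
joined by an edge of $H$ before subdivision, or is adjacent to a common component of $G-U$. There
are $O(n/\log^{30}n)$ huge vertices, and so there are $O(n/\log^{30}n)$ pairs of the first kind.
For the second kind, take a minimal family of components that accounts for all the pairs. Each
member has a pair that no other member has. Contracting each member into an edge between the two
vertices of that pair yields a simple minor of $G$ on the huge vertices. So the family has
$O(n/\log^{30}n)$ members, and there are $O(n/\log^6n)$ pairs.

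Let $u$ and $v$ be huge, and let $a$ and $b$ minimize~\eqref{equation:contacts}. If $a$ or $b$ is
not in $\{u,v\}$, then it is a midpoint. If $a=v$ or $b=u$, then a midpoint is stored with that
contact. The remaining case is $a=u$, $b=v$, and $d_H(u,v)=d_G(u,v)$.

Obtain the first edge $e$ of a shortest $uv$-path of $H'$, and test the vertices represented by
the pins of the block of $e$. To see that this suffices, view the path in $J(H')$ between the
chosen pins of $u$ and $v$. Its maximal subpath that contains $e$ and stays in the block runs from
a pin of $u$ to some pin $g$. By Lemma~\ref{lemma:shrink}(a), $g$ lies on a shortest $uv$-path of
$H$ at positive distance from $u$. So $g$ represents a midpoint unless it is a dart of $v$.

In that case, the corresponding block of $H$ contains a shortest $uv$-path $P$. An entry in the
interior of $P$ has a pin in this block and is found by the tests. Suppose that there is no such
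entry, and expand $P$ to a shortest path of $G$. If its interior avoids $U$, then $u$ and $v$ are
adjacent to a common component of $G-U$. Otherwise, let $y\in U$ be an interior vertex. If $y$
were an end of an unsubdivided edge along $P$, it would be an entry of itself. So $y$ is inside
the path represented by one such edge. Both ends of that edge are entries of $y$, so they are $u$
and $v$. In both cases, the table has a midpoint.

The string $X_{\textit{dist}}$ has $O(n/\log^\delta n)$ bits. A distance or a midpoint takes
$\rho^{O(1)}$ time and reads $\tO(1)$ entries of the adjacency lists.
Theorem~\ref{theorem:main} is proved. \qed

\section{Concluding remarks}
\label{section:6}
We have shown that $o(n)$ bits on top of any adjacency-list representation give exact distances
and shortest paths in subpolynomial time for each unweighted directed graph of bounded Hadwiger
number. The distance bound in the shortest-path query of Lu's encoding scheme can therefore be
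dropped for every graph that the scheme accepts, without losing $\cF$-succinctness.

We do not know whether the query time can be made polylogarithmic with $o(n)$ extra bits for these
graphs, or whether $X_{\textit{dist}}$ can be computed in almost linear time. It is also open
whether the polynomial trade-off of Theorem~\ref{theorem:core} holds for all graphs of bounded
Hadwiger number when only their adjacency lists are accessible.

\end{document}
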